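# Semigroups of algebraic birational transformations in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A birational transformation of a projective variety is called *algebraic* if the degrees of its iterates are bounded. A group of algebraic transformations need not have bounded degree, as the maps $(x,y)\mapsto(x,y+P(x))$ show. Favre ([11], Question 1) asked whether a finitely generated subgroup of the plane Cremona group can behave in this way. Cantat ([6]) showed that such a group is bounded or preserves a rational fibration. Lonjou, Przytycki and Urech ([20]) then proved that it is always bounded, for every surface over every field. Their proofs use the Picard–Manin hyperbolic space and elementary transformations of conic bundles. We know of no published answer in higher dimension.

Here we settle the question in every dimension and every characteristic. Moreover, we impose the hypothesis only on the *positive* words in the generators.

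Our main concern is positive characteristic. Over a finite field, algebraic transformations have finite order, so the question contains the Burnside problem for birational groups. The $p$-adic method of Bass and Lubotzky ([1]) does not apply there, and neither resolution of singularities nor the minimal model program is available.

The proof studies the field $F$ of rational functions whose orbits have bounded degree. A slow growth of degrees produces nonconstant functions with bounded orbits. For one transformation of a surface this goes back to Gizatullin ([12]) and Diller–Favre ([9]); for one map in any dimension, Hu ([13]) has shown that subexponential growth is polynomially bounded. We apply this principle on the generic fibre over $F$, and then show that boundedness along the fibres implies boundedness.

## 2. Bounded semigroups

Let $X$ be a geometrically integral projective variety of dimension $d\ge1$ over a field $k$, and let $L$ be very ample. The degree of a dominant rational self-map $f$ is $f^*L\cdot L^{d-1}$, computed on its graph.

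**Definition 2.1.** A set $S$ of dominant rational self-maps is **bounded** if their degrees are bounded. A map is **algebraic** if the set of its iterates is bounded. A bounded set $S$ has **subexponential growth** if the products of $n$ elements of $S$ have degree at most $e^{o(n)}$.

**Theorem 1.** *Let $k$ be any field and $f_1,\dots,f_m$ dominant rational self-maps of $X$. Suppose that every element of the semigroup they generate is algebraic. Then the $f_i$ are birational and generate a bounded group. Over $\bar k$, this group is birationally conjugate to a subgroup of an algebraic group acting on a normal projective variety.*

**Corollary 1.** *Over any field, a finitely generated subgroup of $\mathrm{Bir}(X)$ consisting of algebraic elements is bounded.*

The geometric part of the proof is the following statement, which does not require finite generation.

**Theorem 2.** *Let $k$ be algebraically closed and let $G\subset\mathrm{Bir}(X)$ be generated by a bounded symmetric set of subexponential growth. Then some nonconstant rational function on $X$ has a $G$-orbit of bounded degree.*

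Section 3 collects known facts. Section 4 shows that the hypothesis of Theorem 1 forces subexponential growth, and Theorem 2 is proved in section 5. Section 6 treats actions which are linear along the fibres of a fibration. These results are combined in section 7.

## 3. Degrees and regularization

Degrees do not change under field extension, so from now on $k$ is algebraically closed. Put $K=k(X)$ and regard birational maps as automorphisms of $K$. A *model* is a normal projective variety with function field $K$. We assume that $X$ is one.

A *class* is the numerical class of a nef $\mathbf R$-Cartier divisor on a model, identified with its pull-backs. We write $\alpha\le\beta$ if $\beta-\alpha$ is pseudo-effective, and put $\deg\alpha=\alpha\cdot L^{d-1}$. Automorphisms of $K$ preserve this order and intersection numbers.

The letters $U,V$ denote nonzero finite-dimensional $k$-subspaces of $K$. Each $V$ defines a base point free system on a suitable model, with class $[V]$. We have $[VV']=[V]+[V']$, and $[aV]=[V]$ for $a\in K^*$. Put $\deg V=\deg[V]$ and $\deg\varphi=\deg\langle1,\varphi\rangle$.

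Siu's inequality ([19], Theorem 2.2.15, valid in any characteristic) says that for big $\beta$,
$$\alpha\le d\,\frac{\alpha\cdot\beta^{d-1}}{\beta^d}\,\beta.\tag{3.1}$$
It has the following standard consequences (compare [8]).

**(D1)** One has $\alpha\le C\deg(\alpha)L$, $\deg(g\alpha)\le C\deg g\deg\alpha$ and $\deg g^{-1}\le C(\deg g)^{d-1}$. Changing $(X,L)$ changes degrees by a bounded factor. A set is bounded if and only if its graphs have bounded degree.

**(D2)** If $k\subset F\subset K$ is a subfield, the degrees of $V\subset F$ computed in $F$ and in $K$ agree up to a bounded factor. One inequality is (D1) on a model of $F$. The other follows by bounding the pull-back of its polarization by a multiple of $L$.

**(D3)** If $1\in V$ and $\varphi$ is algebraic over $k(V)$, then $[\langle1,\varphi\rangle]$ is at most a multiple of $[V]$. Hence the functions with $G$-orbit of bounded degree form a $G$-invariant subfield, algebraically closed in $K$. We call it the *bounded subfield*. It equals $K$ exactly when $G$ is bounded, and it is unchanged on passing to a subgroup of finite index.

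We also use two known theorems.

**Regularization.** *A bounded group acts regularly on some model, and lies in an algebraic subgroup of its automorphism group.* This rests on Weil's theorem ([24]). See Huckleberry–Zaitsev ([14]) over $\mathbf C$, and Yang ([26]) and Brion ([4]) in general.

**Schur's Theorem.** *A finitely generated periodic linear group is finite.* The same follows for subgroups of algebraic groups, by Chevalley's structure theorem, and for groups of automorphisms of a finitely generated abelian group.

## 4. Subexponential growth

**Proposition 4.1.** *Let $S\subset\mathrm{Aut}(K/k)$ be bounded. If all products of elements of $S$ are algebraic, then $S$ has subexponential growth.*

The model for this statement is the Berger–Wang theorem ([2]). We need two lemmas. The second is a lattice form of Levitzki's theorem on nil semigroups of matrices.

**Lemma 4.1.** *Let a family of classes have bounded degree and contain a big class. Then there is a sum $M$ of $d$ members such that $\alpha\le 2d^dM$ for every member $\alpha$.*

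**Proof.** Choose $M$ with $M^d$ at least half the supremum over all such sums. The number $\alpha\cdot M^{d-1}$ is a sum of $d^{d-1}$ products of $d$ members, each at most $2M^d$. Apply (3.1). **QED**

**Lemma 4.2.** *Let a semigroup $\mathcal S$ act on a join-semilattice of finite height with $0$ and $1$, preserving joins and $0$. If every element has a power killing $1$, then for some $n$ all products of $n$ elements kill $1$.*

**Proof.** All joins exist and are finite joins. The decreasing sequence $\bigvee_{T\in\mathcal S^n}T(1)$ stabilizes at some $I=\bigvee_TT(I)$. Suppose $I\ne0$.

Call $J$ invariant if $T(J)\le J$ for all $T$. Take a maximal invariant $J<I$ and pass to the interval $[J,I]$, with the action $x\mapsto T(x)\vee J$. We may thus assume that $0$ and $I$ are the only invariant elements. Then $\bigvee_{T'}T'(x)=I$ for every $x\ne0$. Indeed, this join is invariant, and if it were $0$, then $x$ would be invariant, hence equal to $I$.

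Choose $T$ such that $x=T(I)$ is minimal among the nonzero elements of this form. Since $\bigvee_{T'}TT'(x)=x$, some $TT'(x)$ is nonzero. By minimality $TT'(x)=x$, so no power of $TT'$ kills $I$. This is a contradiction. **QED**

**Proof of Proposition 4.1.** For a big class $M$, put $\|w\|_M=\inf\{t\mid wM\le tM\}$. This is submultiplicative and comparable with $\deg w$. Therefore
$$\lambda=\lim_n\ \sup_{w\in S^n}\|w\|_M^{1/n}=\inf_n\ \sup_{w\in S^n}\|w\|_M^{1/n}$$
does not depend on $M$. Suppose $\lambda>1$.

Apply Lemma 4.1 to the classes $(2^{1/\nu}\lambda)^{-n}wL$, for $n\ge0$ and $w\in S^n$. We obtain big classes $M_\nu$ with
$$wM_\nu\le 2d^{d+1}(2^{1/\nu}\lambda)^nM_\nu\qquad(w\in S^n).\tag{4.1}$$

Fix a nonprincipal ultrafilter on the indices $\nu$, and understand limits and inequalities along it. Consider sequences of classes $\alpha=(\alpha_\nu)$ with $\alpha_\nu\le CM_\nu$ for some $C$. Write $\alpha\preceq\beta$ if $\alpha\le C(\beta+\varepsilon M)$ for a constant $C$ and a sequence $\varepsilon\to0$. The equivalence classes form a join-semilattice under addition, with top element $M$.

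Define the rank of $\alpha$ as the largest $j$ with $\lim\alpha^jM^{d-j}/M^d>0$. It is monotone. Suppose that $\alpha\preceq\beta$ and that both have rank $r$. Then so does $\alpha+\beta$. If $\varepsilon\to0$ slowly enough, binomial expansion gives
$$\beta\cdot(\alpha+\varepsilon M)^{d-1}\le(\alpha+\beta+\varepsilon M)^d\le C\varepsilon^{d-r}M^d\le C'(\alpha+\varepsilon M)^d.$$
By (3.1), $\beta\preceq\alpha$. Thus the semilattice has height at most $d$.

By (4.1), the sequences $T=(\lambda^{-j\nu}w_\nu)$, with $w_\nu\in S^{j\nu}$ and $j\ge1$ independent of $\nu$, form a semigroup acting on it. For every $j$ we can choose $w_\nu$ with $\|w_\nu\|_{M_\nu}\ge\lambda^{j\nu}/2$. So some product of $j$ elements does not kill $M$, and Lemma 4.2 gives a $T$ no power of which kills $M$.

Replacing $T$ by a power, we have $TM\preceq T^2M$. Put $a_i=T^iM\cdot M^{d-1}/M^d$. Then $a_0=1$, $\lim a_1>0$ by (3.1), and
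$$a_{i+1}\le C(a_{i+2}+\varepsilon a_i)\qquad\text{for all }i\ge0.$$
This is a recursive inequality of the kind used by Xie ([25]). Fix $0<\theta<\min(\lim a_1,1/(2C))$. Choose $\nu$ for which this inequality holds and also $a_1\ge\theta$, $\varepsilon_\nu\le\theta/(2C)$ and $\theta\lambda^\nu>1$. Induction gives $a_{i+1}\ge\theta a_i$. Hence the iterates of $w_\nu$ have exponentially growing degree, a contradiction. **QED**

## 5. Bounded functions for subexponential growth

This section proves Theorem 2. By (D2) and induction on $d$, it suffices to prove the following.

**Theorem 2′.** *Under the hypotheses of Theorem 2, suppose that $G$ preserves no subfield of transcendence degree strictly between $0$ and $d$. Then $G$ is bounded.*

Write $|g|$ for the word length in the given generators. Let $p$ be the characteristic of $k$, or $p=2$ in characteristic zero.

*1. Jets.*

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. A point of $X(\Omega)$ is *generic* if it lies on no proper $k$-subvariety.

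Put $X_n=\operatorname{Spec}K^{\otimes n}$. This is the Noetherian space of points of $X^n$ all of whose projections are generic, and $G^n$ acts on it. We describe its points by $n$-tuples of generic points. The dimension of a closed subset means that of its closure in $X^n$. Let $\Delta\subset X_2$ be the diagonal.

For generic $x$ put
$$V(x,j)=\{u\in V_\Omega\mid\operatorname{ord}_xu\ge j\}.$$
Its dimension does not depend on $x$. The multiplicity of a divisor is at most its degree, so $V(x,j)=0$ for $j>\deg V$.

On a suitable model the spaces $V_\Omega/V(x,j)$ form a globally generated bundle $Q_j(V)$. Generically it is a subbundle of the bundle of jets of order $<j$. Therefore
$$u\in V(x,j+s)\ \Longrightarrow\ u\text{ has order}>s\text{ at }x\text{ as a section of }Q_j(V).\tag{5.1}$$

**Lemma 5.1.** *One has $\deg\det Q_j(V)\le C\dim V\deg V$, where $C$ depends only on $(X,L)$.*

**Proof.** Choose $a\ge0$ and an injection $\Omega^1_X\to\mathcal O(aL)^{\oplus d}$ on the smooth locus. Write $V\subset H^0(X,D)$ with $\deg D=\deg V$. Outside codimension two, $Q_j(V)$ is the image of $V\otimes\mathcal O$ in the principal parts of $D$. It has a filtration whose graded pieces are subsheaves of $\operatorname{Sym}^i\Omega^1_X(D)$, with $i\le\deg V$. Such a piece embeds in a sum of copies of $\mathcal O(D+iaL)$. Its degree is therefore at most its rank times $(1+aL^d)\deg V$. **QED**

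The next lemma is a form of F. K. Schmidt's criterion for generic orders (see [23]).

**Lemma 5.2.** *Let $Z$ be a subvariety of a smooth variety over an algebraically closed field, $z$ its geometric generic point, and $W$ a finite-dimensional space of functions regular at $z$. Take étale coordinates in which $Z=\{t_{e+1}=\dots=t_n=0\}$. Let $\operatorname{in}W$ be the set of lowest exponents, in graded lexicographic order, of the expansions at $z$ of the elements of $W_\Omega$. If $q$ is a power of $p$, then $\operatorname{in}W$ is stable under reduction of the first $e$ entries modulo $q$.*

**Proof.** Use Hasse derivatives. We have $\alpha\notin\operatorname{in}W$ if and only if there are rational functions $c_\beta$ on $Z$ with $\partial^\alpha u=\sum_{\beta<\alpha}c_\beta\partial^\beta u$ on $Z$ for all $u\in W$. Apply $\partial^\gamma$, with $\gamma$ supported on the first $e$ entries. This gives $\alpha+\gamma\notin\operatorname{in}W$ whenever $\binom{\alpha+\gamma}{\alpha}\ne0$ in the field. By Lucas' congruence, this holds if $\alpha$ is the reduction of $\alpha+\gamma$. **QED**

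Note that the rank of $W_\Omega\to\mathcal O_z/\mathfrak m_z^j$ is the number of exponents of degree $<j$ in $\operatorname{in}W$.

*2. Almost invariant heights.*

For an integer $N\ge1$ define
$$h(\alpha)=c_N\sup_{g\in G}2^{-|g|/N}\deg(g\alpha),\qquad h(V)=h([V]).$$
The supremum is finite by subexponential growth. Choose $c_N>0$ so that
$$\sup\{\operatorname{ord}_xu/h(V)\mid\dim V>1,\ 0\ne u\in V_\Omega\}=1.\tag{5.2}$$

**In the rest of this section, the positive constants $c,C$ do not depend on $N$.**

The function $h$ is monotone, subadditive and homogeneous, and it satisfies
$$h(gV)\le2^{|g|/N}h(V),\qquad\dim V\le(h(V)+1)^d,\qquad h(\det Q_j(V))\le C\dim V\,h(V).\tag{5.3}$$
The second inequality follows from (5.2). The third is Lemma 5.1 applied to every $gV$.

Apply Lemma 4.1 to the positive rational multiples of classes $[V]$ having height at most $1$. After rescaling we obtain a big class $M=t_0[V_0]$ with
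$$[V]\le h(V)M\ \text{ for all }V,\qquad h(M)\le C,\qquad M^d\le C.\tag{5.4}$$
The last bound follows from the second inequality of (5.3), applied to the complete systems of large multiples of $[V_0]$.

**Definition 5.1.** For nonempty closed sets $Y\subset Y'\subset X_n$, write $Y\ll_bY'$ if the following holds. For every $z\notin Y'$ there are $U$ with $h(U)>0$ and $f\in U^{\otimes n}$ such that $f(z)\ne0$ and $f$ has order at least $h(U)/b$ at every point of $Y$.

**Lemma 5.3.** *If $Y\ll_bY'$, there are $U\ni1$ with $h(U)>0$ and a subspace $\mathcal F\subset U^{\otimes n}$ whose common zeros lie in $Y'$ and whose elements have order at least $h(U)/(Cb)$ on $Y$.*

**Proof.** By Noetherianity, finitely many pairs $(U_i,f_i)$ suffice in Definition 5.1. For large $T$ put $l_i=\lceil T/h(U_i)\rceil$, and let $U$ be the complete system of $\lceil2Tt_0\rceil[V_0]$. Then $h(U)\le CT$. Since $2M-[U_i]/h(U_i)$ is big, we have $a_iU_i^{l_i}\subset U$ for some $a_i\in K^*$. Let $\mathcal F$ be spanned by the $a_i^{\otimes n}f_i^{l_i}$. These have order at least $T/b$ on $Y$. **QED**

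We obtain such functions from determinants. Let $\psi:\mathcal E\to\mathcal E'$ be a morphism of vector bundles, with $\mathcal E^*$ and $\mathcal E'$ globally generated, and suppose that $\psi$ has rank $e$ at $z$. Wedging $\Lambda^e\psi$ with suitable global sections of $\mathcal E^*$ and $\mathcal E'$ gives a section of $\det\mathcal E^*\otimes\det\mathcal E'$. It is nonzero at $z$ and is locally a combination of $e\times e$ minors. We call it a *minor section at $z$*.

*3. A distance between generic points.*

Put
$$\rho(x,y)=\sup_{\dim V>1}\ \frac1{h(V)\dim V}\sum_{j\ge1}\dim\frac{V(x,j)}{V(x,j)\cap V(y,j)}.$$
This is symmetric and satisfies the triangle inequality. For a generator $s$ we have $\rho(sx,sy)\le2\rho(x,y)$. The sets $Z_\delta=\{\rho\le\delta\}$ are closed in $X_2$.

In characteristic zero, small Seshadri constants give fibrations (Nakamaye [22], Hwang–Keum [15]). The triangle inequality for $\rho$ will replace their differentiation argument.

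**Lemma 5.4.** *At the generic point of $X_2$ we have $\rho\ge c_0$, where $c_0>0$ does not depend on $N$.*

**Proof.** Choose $V_1$ and $u\in V_{1,\Omega}$ with $\operatorname{ord}_yu\ge h(V_1)/2>0$. For large $l$ put $V=V_1^{2l}$ and $t=h(V)$. If $t/8\le j\le t/4$, then $W=V(y,j)$ contains $u^lV_1^l$. Hence $\dim W\ge2^{-d-1}\dim V$.

The point $x$ is generic over $\overline{k(y)}$, and by (5.2) all exponents of $W$ at $x$ lie in $[0,t]^d$. Apply Lemma 5.2 with $e=d$ and $t/(8dp)<q\le t/(8d)$. Reduction modulo $q$ has fibres of size at most $(8dp+1)^d$, and its values have degree $<j$. So $W\cap V(x,j)$ has codimension at least $c\dim V$ in $W$. Sum over $j$. **QED**

**Lemma 5.5.** *For some $\delta\ge3^{-d-1}c_0$, the diagonal is an irreducible component of $Z_\delta$.*

**Proof.** Let $d+e(\delta)$ be the largest dimension of an irreducible closed set between $\Delta$ and $Z_\delta$. For $\delta<c_0$ we have $0\le e(\delta)<d$. Hence $e(\delta)=e(3\delta)=e$ for some $\delta$ with $3^{-d-1}c_0\le\delta<c_0/3$. Let $Z\subset Z_\delta$ realize this dimension. We must show that $e=0$.

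For generic $x$, the geometric components of the fibre $Z(x)$ have dimension $e$. They are conjugate over $k(x)$, so they all contain $x$.

Let $s$ be a generator or the identity, acting diagonally. Take components $A$ of $Z(x)$ and $A'$ of $(sZ)(x)$, and a generic point $(y,y')$ of $A\times A'$ over $\overline{k(x)}$. The locus of $(y,y')$ over $k$ lies in $Z_{3\delta}$. Specializing $y$ or $y'$ to $x$ shows that it contains $sZ$ and the transpose of $Z$. By dimension it equals both. Thus $Z$ is symmetric and $G$-invariant, and $(y,y')\in Z$.

It follows that every component $A'$ of $Z(x)$ is a component of $Z(y)$. Let $k'$ be the algebraic closure of the compositum of the fields of definition, over $k$, of these components. Then $k'\subset\overline{k(y)}$, while $y$ has transcendence degree $e$ over $k'$. So $k'$ has transcendence degree $d-e$.

The field $k'$ is stable under $\mathrm{Aut}(\overline{k(x)}/k(x))$, so $k'\cap k(x)$ has the same transcendence degree. Under $k(x)\cong K$ this subfield depends only on $Z$, and it is therefore $G$-invariant. The hypothesis of Theorem 2′ forces $e=0$. **QED**

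**Lemma 5.6.** *One has $\Delta\ll_{C/\delta^2}Z_\delta$.*

**Proof.** Suppose $\rho(x,y)>\delta$, and choose $V$ which shows this. Put $n=\dim V$, $t=h(V)$ and $s=\lfloor\delta t/2\rfloor$. Let $e_j$ be the rank of $V(x,j)\to V_\Omega/V(y,j-s)$. Since $\sum_{j\ge1}\dim\big(V(y,j-s)/V(y,j)\big)\le sn$, we have
$$\sum_{1\le j\le t}e_j>\delta tn-sn\ge\delta tn/2.$$
So some $e_j\ge\delta n/2$.

Regard this map as a morphism of bundles, and take a minor section at $(x,y)$. It is a section of $\det Q_j(V)\boxtimes\det Q_{j-s}(V)$. By (5.3) it lies in $U\otimes U$ with $h(U)\le Cnt$. By (5.1) its order along $\Delta$ is at least $e_j(s+1)\ge\delta^2nt/4$. **QED**

Lemmas 5.3, 5.5 and 5.6 have three consequences.

**(P)** *There are $U\ni1$ and $f_1,\dots,f_d\in U\otimes U$, of order at least $c\,h(U)$ along $\Delta$, which form a system of parameters of $\mathcal O_{X\times X,\Delta}$.* Take $d$ general members of $\mathcal F$.

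**(S)** *Every curve $D$ over $\Omega$ through a generic point $x$ satisfies $M\cdot D\ge c\operatorname{mult}_xD$.* Some $f_i(x,\cdot)$ does not vanish on $D$, so $[U]\cdot D\ge c\,h(U)\operatorname{mult}_xD$. Since $D$ lies on no divisor defined over $k$, (5.4) gives $[U]\cdot D\le h(U)\,M\cdot D$.

**(J)** *For all large $m$, some $V$ with $h(V)\le Cm$ generates the jets of order $<m$ on a dense open subset of $X$.* Add a small ample class to $M$ to make it rational and ample. Then use (S) and the description of Seshadri constants by separation of jets ([19], Theorem 5.1.17; see [21] for positive characteristic).

*4. Counting components.*

The next lemma is the multiplicity estimate familiar from Faltings' product theorem ([10]).

**Lemma 5.7.** *If $Y\ll_bY'$ in $X_n$, the number of irreducible components of $Y'$ contained in $Y$ has a bound depending on $n$ and $b$, but not on $N$.*

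**Proof.** Take $U$ and $\mathcal F$ from Lemma 5.3. Work on the $n$-th power of a model on which $U$ and $V_0$ are base point free, and put $\mathbf M=\sum\mathrm{pr}_i^*M$. Cut $e$ times by general members of $\mathcal F$. Before each cut, discard the components which miss $X_n$ or lie in the base locus. By (5.4), the resulting cycle has $\mathbf M$-degree at most $h(U)^e\,\mathbf M^{dn}$.

Each component in the statement is a component of the base locus. If it has codimension $e$, it occurs in this cycle with multiplicity at least $(h(U)/(Cb))^e$.

Projecting curves to the factors and using (S), we see that $\mathbf M$ has Seshadri constant at least $c$ at every tuple of generic points. So each such component has $\mathbf M$-degree at least $c^{dn-e}$ ([19], Proposition 5.1.9). Their number is at most $(Cb)^ec^{e-dn}\mathbf M^{dn}$, which is bounded by (5.4). **QED**

*5. The graphs.*

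For $z=(x_1,y_1,\dots,x_r,y_r)\in X_{2r}$ consider the map
$$(V\otimes V')_\Omega\longrightarrow\bigoplus_{i=1}^rQ_j(V)_{x_i}\otimes Q_j(V')_{y_i}.\tag{5.5}$$
Let $Y(j,t,\tau)$ be the closed set where (5.5) has rank at most $\tau$ for all $V,V'$ of height at most $t$. Let $G$ act on $X_{2r}$ through the coordinates $y_i$ only. Then $g\Delta^r$ is the $r$-th power of the graph of $g$, and
$$gY(j,2^{|g|/N}t,\tau)\subset Y(j,t,\tau).\tag{5.6}$$

**Lemma 5.8.**

1) *For $j$ large and $t\ge j$, one has $\Delta^r\subset Y(j,t,C_1j^dt^d)$, with $C_1$ independent of $N$ and $r$.*

2) *If $s,t\ge1$, $\sigma>0$ and $Y(j+s,t,\tau)$ is nonempty, then $Y(j+s,t,\tau)\ll_bY(j,t,\tau+\sigma)$ with $b=Crt^{2d+1}/(s\sigma)$.*

**Proof.** 1) Taking powers in (P), we may assume that the $f_i$ have order at least $2j$ and that $h(U)\le Cj$. The rank of (5.5) on $\Delta^r$ is then at most the $k$-dimension $R$ of the image of $V\otimes V'$ in $\mathcal O_{X\times X,\Delta}/(f_1,\dots,f_d)$.

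Lift a basis of this image and multiply it by all monomials of degree at most $l=\lfloor t/j\rfloor$ in the $f_i$. The products are linearly independent, since the $f_i$ form a regular sequence. They lie in $VU^l\otimes V'U^l$. By (5.3), $Rl^d/d!\le Ct^{2d}$.

2) If $z\notin Y(j,t,\tau+\sigma)$, some map (5.5) has rank $e>\tau+\sigma$ at $z$. By (5.3), a minor section at $z$ lies in $U^{\otimes2r}$ with $h(U)\le Crt^{2d+1}$. At a point of $Y(j+s,t,\tau)$, (5.1) shows that a subspace of codimension at most $\tau$ in $(V\otimes V')_\Omega$ gives sections of order $>s$. All $e\times e$ minors therefore have order at least $s\sigma$ there. **QED**

**Proof of Theorem 2′.** Given positive integers $a$ and $j$, put
$$m=aj,\qquad t=Cm,\qquad\tau=C_1(2j)^d(2t)^d,$$
where $C\ge1$ is as in (J). Let $q$ be a power of $p$ with $j/(2dp)<q\le j/(2d)$. Since $\tau$ is a constant times $a^dj^{2d}$, we can fix $a$, independently of $N$ and of large $j$, so that
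$$2\tau\le\tfrac12a^{d+1}q^{2d}.\tag{5.7}$$
Put $r=a^{d+1}+1$ and $\kappa=3(dr+1)$. We will choose $N$ large, and then $j$ a large multiple of $\kappa$. For $0\le i\le\kappa$ set
$$Y_i=Y\big((2-i/\kappa)j,\ 2^{1-i/\kappa}t,\ (1+i/\kappa)\tau\big).$$
By Lemma 5.8 and (5.6),
$$\Delta^r\subset Y_0,\qquad Y_i\ll_bY_{i+1},\qquad gY_i\subset Y_{i+1}\quad\text{for }|g|\le N/\kappa.$$
Here $b=Cr\kappa^2t^{2d+1}/(j\tau)$ depends on neither $N$ nor $j$.

Consider the largest dimension of an irreducible closed set between $\Delta^r$ and $Y_i$. It is nondecreasing in $i$ and lies in $[dr,2dr]$, so it is the same for some $i$ and $i+3$. Let $Z\subset Y_i$ realize it.

For $|g|\le N/\kappa$, the set $gZ$ lies in $Y_{i+1}$ and is a component of $Y_{i+2}$. Indeed, $g^{-1}$ would carry a larger irreducible set into $Y_{i+3}$, and its image would contain $\Delta^r$. By Lemma 5.7 there are at most $C_2$ such sets $gZ$, with $C_2$ independent of $N$.

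Now fix $N>\kappa(C_2+1)$. Two consecutive balls of $G$ then give the same set of translates of $Z$. So this set is the whole orbit, and we obtain
$$g\Delta^r\subset Y_\kappa=Y(j,t,2\tau)\qquad\text{for every }g\in G.\tag{5.8}$$

By (J), choose $V$ with $h(V)\le t$ which is regular and generates the jets of order $<m$ on a smooth dense open set $X^\circ$. For $W\subset V\otimes V$ of codimension at most $2\tau$, put
$$B(W)=\{z\in X^\circ\times X^\circ\mid\operatorname{rank}(W\to\mathcal O_z/\mathfrak m_z^j)<q^{2d}/2\}.$$

We claim that $\dim B(W)\le d$. Otherwise apply Lemma 5.2 to a subvariety of $B(W)$ of dimension $d+1$. At most $2\tau$ exponents of degree $<m$ are missing from $\operatorname{in}W$. Each exponent of $[0,q)^{2d}$ which is missing forces $a^{d+1}$ missing exponents in $[0,aq)^{d+1}\times[0,q)^{d-1}$, all of degree $<m$. By (5.7), at least half of $[0,q)^{2d}$ lies in $\operatorname{in}W$. These exponents have degree $<j$, which contradicts the definition of $B(W)$.

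Let $g\in G$. By (5.8) and semicontinuity, vanishing to order $j$ at any $r$ points of the graph of $g$ in $X^\circ\times X^\circ$ imposes at most $2\tau$ conditions on $V\otimes V$. If this graph lay in no $B(W)$, we could choose the points successively so that each imposes at least $q^{2d}/2$ new conditions. This is impossible, since $rq^{2d}/2>2\tau$.

Thus every graph is a component of some $B(W)$. These sets form an algebraic family over finitely many Grassmannians, so the closures of their components have bounded degree. **QED**

## 6. Semilinear actions

Let a connected algebraic group $H$ act on a model $B$ of a field $F$. Let $G$ be a finitely generated group with a homomorphism to $H(k)$ having dense image. Let $\Pi$ be a submonoid which generates $G$ as a group. Then $\Pi$ is also dense in $H$.

Suppose that $G$ acts on an $F$-vector space $W$ by semilinear maps, defined up to scalars. Fix a basis, let $A_g\in\mathrm{PGL}(W)$ be the matrix of $g$, and let $\operatorname{ht}(g)$ be the degree of the $k$-span of its entries.

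**Proposition 6.1.** *If $\operatorname{ht}$ is bounded on $\langle g\rangle$ for every $g\in\Pi$, then it is bounded on $G$.*

For a prime divisor $E\subset B$, let $\sigma(E)$ be the homothety class of the $\mathcal O_E$-lattice spanned by the basis. The distance between two lattice classes is the difference between their largest and smallest elementary divisors. Since $\operatorname{div}(\det A_g)$ has degree zero, $\operatorname{ht}(g)$ agrees up to a bounded factor with
$$\sum_E\deg E\cdot\operatorname{dist}\big(g\sigma(E),\sigma(gE)\big).\tag{6.1}$$
By finite generation, only finitely many $G$-orbits of divisors contribute. Each orbit is a single divisor or is infinite, and $\deg E$ is constant on it. The proposition therefore follows from Lemmas 6.1 and 6.3.

*1. Invariant divisors.*

**Lemma 6.1.** *The contribution of an invariant divisor to (6.1) is bounded.*

**Proof.** Let $v=\operatorname{ord}_E$. Conjugation gives a semilinear action on $W'=\operatorname{End}W$, and it suffices to find an invariant norm on $W'$. We write norms additively, as $\nu(\sum c_ie_i)=\min(v(c_i)+x_i)$ for a basis $e_i$ and real weights $x_i$.

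Choose a finite generating set $S\subset\Pi$ of $G$ containing $1$. Let $\mu(\nu)\ge0$ be the least number such that $\nu(su)\ge\nu(u)-\mu(\nu)$ for all $s\in S$ and all $u$. For a fixed basis, $\mu$ has the form $\max(m_{ij}+x_j-x_i)$ with $m_{ij}\in\mathbf Z\cup\{-\infty\}$. Its minimum over the weights is the largest mean of the $m_{ij}$ along a cycle, a rational number with denominator at most $\dim W'$. Hence $\mu$ attains its minimum over all norms, at some $\nu$.

Suppose $\mu>0$. The elements of $S$ induce semilinear maps of degree $-\mu$ on $\operatorname{gr}_\nu W'$. These act on the lattice of graded subspaces over $\operatorname{gr}_vF$, which has finite height. Every word in these maps is nilpotent, because its powers are bounded on $W'$.

By Lemma 4.2, all words of some length $n$ act by zero. So there is $\mu'<\mu$ with $\nu(wu)\ge\nu(u)-n\mu'$ for all $w\in S^n$. Put
$$\nu'(u)=\min_{0\le l<n}\ \min_{w\in S^l}\big(\nu(wu)+l\mu'\big).$$
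Its balls form a periodic chain of lattices, so it is a norm of the above form. It satisfies $\mu(\nu')\le\mu'$, a contradiction.

Thus $\mu=0$, and $s\Lambda\subset\Lambda$ for each ball $\Lambda$ and each $s\in S$. The lattices $s^l\Lambda$ all contain a fixed lattice, so $s\Lambda=\Lambda$. **QED**

*2. Infinite orbits.*

As in [20], we test the hypothesis on elements $t^n\gamma$. This requires orbits which avoid a given finite set.

**Lemma 6.2.** *Let $Z$ be a homogeneous $H$-variety of positive dimension. There are $t\in\Pi$ and dense open sets $H^\circ\subset H$ and $Z^\circ\subset Z$ such that:*

1) *every $t$-periodic point of $Z$ is fixed and lies outside $Z^\circ$;*

2) *if $\gamma\in H^\circ$, both $x$ and $\gamma x$ lie in $Z^\circ$, and $\mathcal B\subset Z$ is finite, then for some $n>0$ one has $(t^n\gamma)^lx\notin\mathcal B$ for all $l\ne0$.*

**Proof.** We may assume that $H$ acts faithfully. We always replace $t$ by a power whose cyclic group has connected closure, so that periodic points are fixed. Let $H_z$ be a stabilizer.

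If $A=H/H_z[H,H]$ is nontrivial, choose $t$ of infinite order in $A$ and a homomorphism $\chi:A(k)\to\mathbf Q$ with $\chi(t)\ne0$. Map $Z$ equivariantly to $A$. Then $(t^n\gamma)^l$ changes $\chi$ by $l(n\chi(t)+\chi(\gamma))$. The lemma holds with $H^\circ=H$ and $Z^\circ=Z$.

Otherwise $H$ is not nilpotent. It is affine, because $H_z$ and $[H,H]$ are affine (see [5]). Choose a representation $R$ and an equivariant injection $Z\to\mathbf P(R)$ whose image spans.

Some $t\in\Pi$ has two eigenvalues whose ratio is not a root of unity. Indeed, the matrices of $G$ lie in a finitely generated field, over which only finitely many roots of unity have bounded degree. If no such $t$ existed, density and connectedness would make the image of $H$ in $\mathrm{PGL}(R)$ unipotent.

Consider all decompositions $R=R^+\oplus R^-$ into nonzero sums of generalized eigenspaces of $t$. Define $H^\circ$ by the conditions $\gamma R^+\cap R^-=0$, and let $Z^\circ$ be the complement of all the $\mathbf P(R^+)$. Then 1) holds.

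To prove 2), specialize the finitely many data to a global field. We keep the relevant determinants and coordinates nonzero, and keep a ratio of eigenvalues from being a root of unity. It suffices to prove 2) after specialization. Choose a place at which this ratio has absolute value different from $1$. For a suitable decomposition, some $a>b>0$ and all large $n$, the map $t^n$ multiplies norms by at least $a^n$ on $R^+$ and by at most $b^n$ on $R^-$.

Put $w_n=t^n\gamma$ and lift $x$ to a vector. For large $n$, transversality gives by induction on $l\ge1$
$$\|w_n^lx\|\ge(ca^n)^l\|x\|,\qquad\|w_n^{-l}x\|\ge(cb^{-n})^l\|x\|.$$
The same induction shows that these vectors have directions within $O((b/a)^n)$ of $R^+$ and $\gamma^{-1}R^-$ respectively. On the cyclic subspace generated by $x$, the map $w_n$ therefore has eigenvalues $\alpha,\beta$ with $|\alpha/\beta|\ge c^2(a/b)^n$. Their degrees over the global field are bounded, so $\alpha/\beta$ has Weil height at least $c'n$.

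Suppose that $w_n^lx$ is proportional to $y\in\mathcal B$. Write $y=P(w_n)x$, with $\deg P$ less than the dimension of the cyclic subspace. By Cramer's rule, $P$ has height $O(n)$, and so do $\alpha$ and $\beta$. The equation
$$(\alpha/\beta)^l=P(\alpha)/P(\beta)$$
now bounds $|l|$ independently of $n$.

Finally, let $T$ be the identity component of the closure of $\langle t\rangle$ after specialization. For fixed $l\ne0$, the map $\theta\mapsto(\theta\gamma)^lx$ from $T$ to $\mathbf P(R)$ is not constant. Indeed, for $\theta=t^n$ with $n\to+\infty$ and $n\to-\infty$, its values approach two disjoint projective subspaces. So we need only avoid finitely many proper closed subsets of $T$. This is possible, since the large positive powers of $t$ which lie in $T$ are dense. **QED**

**Lemma 6.3.** *The contribution of an infinite orbit $O$ to (6.1) is bounded.*

**Proof.** A *section* assigns a lattice class to each divisor in $O$. It suffices to find a $G$-invariant section which agrees with $\sigma$ outside a finite set.

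Let $\sigma'$ be any section agreeing with $\sigma$ outside a finite set. If $g\in\Pi$ and $x\in O$ has infinite $g$-orbit, then
$$g^{2l}\sigma'(g^{-l}x)=\sigma'(g^lx)\qquad\text{for large }l.\tag{6.2}$$
Indeed, $\sigma'$ is $g$-equivariant outside a finite set. If (6.2) failed, the sum (6.1) for $g^m$ would have at least $m-O(1)$ nonzero terms.

Regard $O$ as a dense subset of $Z=H/H_E$, for some $E\in O$, and apply Lemma 6.2. By (6.2), a finite modification $\sigma_t$ of $\sigma$ is $t$-equivariant on every infinite $t$-orbit. We claim that
$$\gamma\sigma_t(x)=\sigma_t(\gamma x)\qquad\text{if }\gamma\in\Pi\text{ and }x,\gamma x\in O\cap Z^\circ.\tag{6.3}$$

First let $\gamma\in H^\circ$. Let $\mathcal B$ consist of $x$ and of the finitely many $y$ such that $\sigma_t$ fails to be $\gamma$-equivariant at $y$ or $t$-equivariant at $\gamma y$. Choose $w=t^n\gamma\in\Pi$ by Lemma 6.2. The $w$-orbit of $x$ is infinite. Since $t$-periodic points are fixed, $\sigma_t$ is $w$-equivariant at every point of this orbit other than $x$. By (6.2) it is $w$-equivariant at $x$ as well. As $\gamma x$ has infinite $t$-orbit, this proves (6.3).

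For general $\gamma\in\Pi$, choose $\gamma'\in\Pi$ with $\gamma',\gamma'\gamma\in H^\circ$ and $\gamma'\gamma x\in Z^\circ$, and apply the first case twice.

For any $x\in O$, put $\tilde\sigma(x)=\gamma^{-1}\sigma_t(\gamma x)$, where $\gamma\in\Pi$ and $\gamma x\in Z^\circ$. By (6.3), this equals $\gamma'\sigma_t(\gamma'^{-1}x)$ for every $\gamma'\in\Pi$ with $\gamma'^{-1}x\in Z^\circ$. So $\tilde\sigma$ is well defined. It is $\Pi$-invariant, hence $G$-invariant, and it agrees with $\sigma_t$ on $Z^\circ$.

The set where $\tilde\sigma\ne\sigma$ is not dense in $Z$, and each $g\in G$ preserves it up to a finite set. The union of the positive-dimensional components of its closure is therefore $H$-invariant, and so is empty. **QED**

## 7. The proof of Theorem 1

The degree of the field extension defined by $f^n$ is the $n$-th power of that for $f$, and it is at most $C(\deg f^n)^d$. So an algebraic map is birational, and by (D1) it generates a bounded group.

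We thus have a finitely generated group $G\subset\mathrm{Aut}(K/k)$, generated by a monoid $\Pi$ of algebraic elements. If the image of $\Pi$ in a quotient of $G$ is periodic, it is the whole quotient.

We may replace $G$ by a normal subgroup $G_0$ of finite index, and $\Pi$ by $\Pi\cap G_0$. Indeed, choose $p_c,p'_c\in\Pi$ representing each coset $c$ and its inverse, with $p_1=1$. The Schreier generators of $G_0$ are then $(p_csp'_{cs})(p_{cs}p'_{cs})^{-1}$, with $s\in\Pi$.

Let $F$ be the bounded subfield, and suppose that $F\ne K$. By regularization, $G$ acts on a model $B$ of $F$ through a dense subgroup of an algebraic group $H\subset\mathrm{Aut}(B)$. We may assume that $H$ is connected.

*1. Boundedness along the fibres.*

Since $F$ is algebraically closed in $K$, the compositum $\bar K=K\bar F$ is well defined. Write $\deg_F$ for degrees in $\bar K$ over $\bar F$. Restriction to a general fibre over $B$ gives $\deg_FV\le C\deg V$.

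**Lemma 7.1.** *Some $\varphi\in K\setminus F$ has a $G$-orbit on which $\deg_F$ is bounded.*

**Proof.** For $g\in\Pi$, regularize $\langle g\rangle$ on a model $X_g$, and let $T_g$ be its closure in $\mathrm{Aut}(X_g)\times H$. This algebraic group preserves the graph of $X_g\dashrightarrow B$. It therefore acts on $K$ as a bounded group, and it induces on $F$ its image in $H$. The positive powers of $g$ are dense in $T_g$.

The images of the $G$-conjugates of the identity components $T_g^0$ generate a closed normal subgroup of $H$. The image of $\Pi$ in the quotient is periodic, so the quotient is trivial by Schur's Theorem. Hence a finite product $\Theta$ of such conjugates maps onto $H$.

Choose a finite set $S\subset\Pi$ which generates $G$ and contains the elements used in $\Theta$. Put $\Sigma=\bigcup_{s\in S}T_s$. This is a bounded symmetric set, and $\Theta\subset\Sigma^n$ for some $n$.

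By Proposition 4.1, the set of positive powers of elements of $S$ has subexponential growth. The degree is lower semicontinuous in algebraic families, since a special graph is a component of the limit of the general graphs (compare [14], Lemma 5.1). By density, $\Sigma$ has subexponential growth.

Let $P$ be the set of elements of $\Theta^{-1}\Sigma\Theta$ acting trivially on $F$, and put $\Gamma=\langle P\rangle$. Since $\Sigma\Theta\subset\Theta P$, we have $G\subset\Theta\Gamma$. The set $P$ is bounded, symmetric and of subexponential growth, also over $\bar F$. Theorem 2 gives an element of $\bar K\setminus\bar F$ whose $\Gamma$-orbit has bounded $\deg_F$.

The conjugates of this element over $K$ have the same property. So do the coefficients of its minimal polynomial, and one of them, $\varphi$, lies outside $F$. Finally, (3.1) on the geometric generic fibre gives $\deg_F(\theta\psi)\le C\deg_F\psi$ for all $\theta\in\Theta$ and $\psi\in K$. Thus $\varphi$ has the required property. **QED**

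The functions whose orbits have bounded $\deg_F$ form an invariant subfield. Replacing $K$ by it, we may assume that $\deg_F$ is bounded on every orbit.

*2. Linearization.*

Let $F^\sharp$ be the perfect closure of $F$. The group acts on the regular extension $KF^\sharp/F^\sharp$. Any finite amount of data over $F^\sharp$ is defined over some $F^{1/q}$, where $q$ is a power of the characteristic exponent. Replacing $(F,K)$ by $(F^{1/q},KF^{1/q})$ for large $q$ preserves our assumptions and makes $K/F$ regular.

**Lemma 7.2.** *After such an extension, and after passing to an invariant subfield and a subgroup of finite index, there are a finite-dimensional $F$-subspace $W\subset K$ of dimension at least two and elements $a_g\in K^*$ such that $a_g\,gW=W$ for all $g\in G$.*

**Proof.** We use three classical facts about a normal projective variety over an algebraically closed field. Here the Albanese variety is the one universal for rational maps.

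- The group $\mathrm{Cl}^0$ of algebraically trivial Weil divisor classes comes by pull-back from the Albanese variety ([17], Chapter VI, §1).
- The group $\mathrm{Cl}/\mathrm{Cl}^0$ is finitely generated ([18]).
- A divisorial valuation becomes a divisor after finitely many normalized blow-ups of its centres (Zariski; [16], Lemma 2.45). This holds over any field.

*Case 1: the Albanese torsor of $KF^\sharp/F^\sharp$ has positive dimension.* The group acts semilinearly on the normalization $Y$ of the image of the Albanese map. We may assume that $Y$ and this action are defined over $F$, and that $K=F(Y)$.

For $g\in\Pi$, the connected group $T_g^0$ acts by translations on the Albanese torsor of $K/k$. By Schur's Theorem, the linear part of the action of $G$ on this torsor is finite. So $G$ is bounded on the image of the absolute Albanese map, and the function field of this image lies in $F$. Consequently, on any model over $k$, the classes in $\mathrm{Cl}^0$ are represented by divisors which do not dominate $B$.

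Only finitely many prime divisors of $Y$ fail to appear on $X_g$. They are permuted by $g$, so their centres are $T_g^0$-invariant. Blowing up equivariantly, we may assume that they all appear. Then $\mathrm{Cl}(Y)$ is a quotient of $\mathrm{Cl}(X_g)/\mathrm{Cl}^0(X_g)$, on which $T_g^0$ acts trivially.

Thus $\mathrm{Cl}(Y)$ is finitely generated, and every $g\in\Pi$ acts on it with finite order. By Schur's Theorem, a subgroup of finite index fixes a very ample class. Take for $W$ its space of sections.

*Case 2: the Albanese torsor is a point.* We work over $F^\sharp$, on a model $Y$ of dimension $e$, and descend $W$ at the end. Effective divisors of bounded degree on $Y$ now lie in finitely many linear equivalence classes. Following Cantat and Cornulier ([7]), we let $G$ act on valuations.

Let $\mathcal D$ be the set of valuations given by prime divisors of $Y$. We first bound the number of $v\in\mathcal D$ with $v\circ g\notin\mathcal D$. Take a finite map $Y\to\mathbf P^e$, let $Y^\circ$ be the preimage of $\mathbf A^e$, and choose generators $\varphi_i$ of $\mathcal O(Y^\circ)$. Pushing forward polar divisors gives nonzero polynomials $P_g$ on $\mathbf A^e$, of bounded degree, with $P_g\cdot g^{-1}\varphi_i\in\mathcal O(Y^\circ)$ for all $i$.

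Suppose that $v\in\mathcal D$ is centred on $Y^\circ$, that $v(g\varphi_i)\ge0$ for all $i$, and that $v(gP_g)=0$. Then $v\circ g$ has a centre on $Y^\circ$ whose local ring contains $g^{-1}\mathcal O(Y^\circ)$, and hence contains $g^{-1}\mathcal O_v$. So $v\circ g\in\mathcal D$. These conditions exclude a bounded number of valuations.

By the theorem of Brailovsky, Pasechnik and Praeger ([3]), a set which differs from each of its translates by a bounded number of elements differs from an invariant set by a finite set. Let $\mathcal A$ be such an invariant set of divisorial valuations. Blowing up $Y$, we may assume that $\mathcal A$ is a cofinite subset of $\mathcal D$. Write $\operatorname{div}_{\mathcal A}$ for the part of a principal divisor supported on $\mathcal A$.

Suppose that some nonconstant $u$ has $\operatorname{div}_{\mathcal A}u=0$. The divisors of the $gu$ have bounded coefficients and are supported on $\mathcal D\setminus\mathcal A$, so there are finitely many of them. A subgroup of finite index then preserves $W=\langle1,u\rangle$.

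Otherwise take a nonconstant $\varphi$, and let $D$ be the polar part of $\operatorname{div}_{\mathcal A}\varphi$. The divisors $gD$ have bounded degree, so they lie in finitely many classes on $Y$. After passing to a subgroup of finite index, we have
$$gD=D+\operatorname{div}_{\mathcal A}a_g,$$
with $a_g$ unique up to a constant. If $gD\sim g'D$ on $Y$, then $a_g/a_{g'}$ has divisor $gD-g'D$ on $Y$. Hence the $a_g$ have bounded degree.

The functions $a_g$ and $a_g\,g\varphi$ have poles bounded by $D$ along $\mathcal A$, and poles of bounded order along $\mathcal D\setminus\mathcal A$. They therefore span a finite-dimensional space $W$, which contains $1$ and $\varphi$. Since $a_{g\gamma}$ and $a_g\,ga_\gamma$ agree up to a constant, $a_g\,gW=W$. **QED**

*3. End of the proof.*

Let $w_0,\dots,w_n$ be a basis of $W$. The maps $w\mapsto a_g\,gw$ define a semilinear action up to scalars. Indeed, an element of $K$ which multiplies $W$ into itself is algebraic over $F$, and so lies in $F$. We verify the hypothesis of Proposition 6.1.

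Let $K'$ be the fraction field of the $(n+2)$-nd tensor power of $K$ over $F$. By (D2) and (D3), each $g\in\Pi$ acts on $K'$ as an algebraic element. The $n+2$ copies of $[w_0:\dots:w_n]$ form a projective frame over $K'$, because the $w_i$ are linearly independent over $F$.

The transpose of $A_g$ carries this frame to its image under $g$. By Cramer's rule, the entries of $A_g$ are, up to a common factor, fixed polynomials in the coordinates of the two frames. Applying this to the powers of $g$ and using (D2), we see that $\operatorname{ht}$ is bounded on $\langle g\rangle$.

By Proposition 6.1, $\operatorname{ht}$ is bounded on $G$. Now $g(w_1/w_0)$ is a quotient of two linear forms in the $w_i$ whose coefficients are entries of $A_g$, so its degree is bounded. This means that $w_1/w_0\in F$, contrary to linear independence.

Therefore $F=K$ and $G$ is bounded. The last assertion of Theorem 1 follows by regularization. **QED**
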